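\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Fou}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\uu}{\mathfrak u}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
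\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Invariant Distributions\\ and Regular Orbital Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Summary}
Let $F$ be a local field. The main theorem of Gourevitch's thesis \cite{Gou}
says that the distributions on $\GL_{n+1}(F)$ fixed by
$\GL_n(F)$-conjugation are also fixed by transposition. We strengthen it to a
description of all these distributions.

\begin{theorem*}
The regular semisimple orbital integrals span a weakly dense subspace of the
space of $\GL_n(F)$-invariant Schwartz distributions on $\GL_{n+1}(F)$.
\end{theorem*}

This holds for all $n$, over every local field, and after a twist by any
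character. In characteristic zero we prove the same for unitary and orthogonal
groups. In particular we obtain the density principle conjectured for both
sides of the Jacquet--Rallis relative trace formula.

\setcounter{section}{-1}
\section{Introduction}

Let $E$ be $F\times F$, a quadratic field extension of $F$, or $F$ itself. Let
$V$ be a non-degenerate Hermitian $E$-module of rank $n$ and let $G$ be its
isometry group. Thus $G$ is $\GL_n(F)$, a unitary group, or an orthogonal
group. In the last two cases we assume that $F$ has characteristic zero. Let
$G'$ be the isometry group of a non-degenerate orthogonal sum $V\oplus Ee$. The
group $G$ acts on $G'$ by conjugation.

An element $\gamma\in G'$ is \emph{regular semisimple}, or \emph{regular} for
short, if $e$ is a cyclic vector for $E[\gamma]$. Its orbit is then closed and
its stabilizer is trivial. For a character $\chi$ of $G$ it defines the orbital
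integral
\[
O_\gamma(f)=\int_G f(g\gamma g^{-1})\chi(g)\,dg .
\]
We say that $G'$ \emph{has the density property} if the $O_\gamma$ span a weakly
dense subspace of the space of $(G,\chi)$-equivariant Schwartz distributions.
Over a non-Archimedean field all distributions are Schwartz.

\begin{introtheorem}\label{A}
Let $F$ be any local field and let $\chi$ be any character of $\GL_n(F)$, not
necessarily unitary. Then $\GL_{n+1}(F)$ has the density property.
\end{introtheorem}

\begin{introtheorem}\label{B}
Let $F$ be a local field of characteristic zero. The following spaces have the
density property.
\begin{enumerate}
\item[(i)] The groups $G'=\mathrm U(V\oplus Ee)$ and $G'=\mathrm O(V\oplus Fe)$,
for the restriction to $G$ of any character of $G'$.
\item[(ii)] The space $S_{n+1}=\{\gamma\in\GL_{n+1}(E)\mid\gamma\bar\gamma=1\}$,
where $E/F$ is a quadratic extension, for the conjugation action of $\GL_n(F)$
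and any character. Here $\gamma$ is regular if the last basis vector is cyclic
for $\gamma$ and for $\gamma^t$.
\end{enumerate}
\end{introtheorem}

Both follow from a linear statement. Let $\g$ be the Lie algebra of $G$, and
call $(A,v)\in\g\times V$ regular if $E[A]v=V$.

\begin{introtheorem}\label{C}
The space $\g\times V$ has the density property for every character of $G$.
\end{introtheorem}

\subsection{The techniques and the structure of the proof}

Let $K$ be the space of test functions whose regular orbital integrals vanish.
We have to show that it dies in the coinvariants. By induction on $n$ its image
is supported on $\la v,v\ra=0$. For non-Archimedean $F$ this image is therefore
fixed by the Weil representation of $\SL_2$. This use of the Weil
representation comes from \cite{RS,AGRS}, and it was applied to orbital
integrals in \cite{BP}.

The proofs of the multiplicity one theorems continue by excluding certain
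distributions of small support, that is, small \emph{quotients} of the
coinvariants. We have to exclude a small \emph{subspace}. A stratification by
orbits does not do this directly, since coinvariants are not exact.

For non-Archimedean $F$ we use filtrations in which stratifications alternate
with partial Fourier transforms on $\g$. For $\GL_n$ the graded pieces have no
higher homology. For the other groups we pass to successive quotients on which
enough operators act locally finitely. For Archimedean $F$ we attach a
$D$-module to a functional on $K$ and show that its singular support is too
small.

\subsection{Remarks}

Invariance under transposition was proved in \cite{AGRS} for $p$-adic fields
and in \cite{AG,SZ} for Archimedean fields, and \cite{Gou} gives a uniform
account. Mezer \cite{Me1,Me2} extended it to all positive characteristics.

For $S_{n+1}$ and the quadratic character of $E/F$, the density property is the
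conjectural \emph{density principle} of Rapoport, Smithling and Zhang
\cite[\S5]{RSZ}. See also \cite[\S6.2.2]{CZ}, and \cite{MSY}, where it is still
described as expected. To our knowledge it was known only for $n\le2$, by the
work of W.~Zhang \cite{Zh1} over $p$-adic fields. For general $n$, Chaudouard
and Zydor \cite{CZ} proved that the geometric terms of the Jacquet--Rallis trace
formula depend only on regular orbital integrals.

We borrow several ideas. The recursion in section \ref{SecGL} is inspired by
Bernstein's work on the mirabolic subgroup \cite{Ber}. Automorphisms like those
in Proposition \ref{qj} appear in \cite{Me1}. The dimension count in subsection
\ref{SecCount} extends the Key Lemma of \cite[\S4.5]{Gou} and \cite{AG}. The
bound in subsection \ref{SecOrth} is of the kind given by the vanishing theorem
of McGerty and Nevins \cite{MN}. We prove it directly, using Koszul complexes in
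the spirit of \cite{SV}.

We do not treat unitary and orthogonal groups in positive characteristic,
because Lemma \ref{Key} divides by binomial coefficients. Over $\R$ and $\C$ we
consider only Schwartz distributions.

\subsection{Applications}

We do not use the multiplicity one theorems, and we recover the main theorem of
\cite{Gou}.

\begin{introcorollary}
Over any local field, transposition fixes all $\GL_n(F)$-invariant distributions
on $\GL_{n+1}(F)$.
\end{introcorollary}
\begin{proof}
A regular matrix $\left(\begin{smallmatrix}A&v\\ \phi&c\end{smallmatrix}\right)$
is determined up to conjugacy by $c$, the characteristic polynomial of $A$ and
the numbers $\phi(A^jv)$. So it is conjugate to its transpose. Hence all regular
orbital integrals are transposition invariant, and Theorem \ref{A} applies. For
Archimedean $F$ one passes from Schwartz distributions to all distributions by
\cite[\S1.6]{Gou}.
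\end{proof}

\begin{introcorollary}
Let $E/F$ be a quadratic extension of $p$-adic fields with quadratic character
$\eta$. Let $V_0,V_1$ be the two Hermitian spaces of dimension $n\geq1$ and let
$\la e,e\ra=1$. The Jacquet--Rallis transfer induces an isomorphism
\[
\Sc^*(S_{n+1})^{\GL_n(F),\,\eta\circ\det}\cong
\bigoplus_{i=0,1}\Sc^*(\mathrm U(V_i\oplus Ee))^{\mathrm U(V_i)} .
\]
\end{introcorollary}
\begin{proof}
By \cite{Zh2}, every test function on either side has a transfer to the other.
So transfer identifies the spaces of test functions modulo those with vanishing
regular orbital integrals. By Theorem \ref{B} these quotients are the
coinvariants. Take duals.
\end{proof}

\subsection{Structure of the paper}

Section \ref{SecTools} collects formal properties of density. In section
\ref{SecRed} we reduce to Theorem \ref{C} and begin its proof. We finish the
non-Archimedean case in section \ref{SecGL} for $\GL_n$ and in section
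\ref{SecUO} for the other groups. Section \ref{SecArch} treats the Archimedean
case.

\section{Tools to work with orbital integrals}\label{SecTools}

In this section $G$ is the group of $F$-points of any reductive group and $\chi$
is a character of $G$. Let $G$ act on $Z$, an analytic manifold if $F$ is
non-Archimedean and a Nash manifold otherwise. Suppose that $Z$ has a dense open
invariant set of \emph{regular} points, with closed orbits and trivial
stabilizers. We write $\Sc(Z)$ for the Schwartz space, with the action
$(gf)(z)=f(g^{-1}z)$. For Schwartz spaces, $l$-sheaves and Frobenius descent see
\cite{BZ} and \cite[\S\S1.1--1.3]{Gou}.

\begin{definition}
A distribution $\xi\in\Sc^*(Z)$ is \textbf{equivariant} if
$\xi(gf)=\chi(g)\xi(f)$. A function is \textbf{negligible} if all equivariant
distributions kill it. We denote by $K(Z)$ the common kernel of the
distributions $O_z(f)=\int_Gf(gz)\chi(g)dg$ with $z$ regular.
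\end{definition}

The density property says that every $f\in K(Z)$ is negligible. For
non-Archimedean $F$, negligible means zero in the $\chi$-coinvariants.

\begin{lemma}\label{Formal}
\begin{enumerate}
\item[(i)] If $(G_1,Z_1)$ and $(G_2,Z_2)$ have the density property, so does
their product. If $G$ acts trivially on $\Omega\ne\emptyset$, then $Z$ has it if
and only if $Z\times\Omega$ does.
\item[(ii)] Let $H\subset G$ be a reductive subgroup and $Z$ an $H$-space. Then
$G\times_HZ$ has the density property for $\chi$ if and only if $Z$ has it for
$\chi|_H$.
\item[(iii)] Let $\pi$ be an invariant algebraic map from $Z$ to a vector space
$B$. Let $\Omega\subset B$ be open, and semi-algebraic if $F$ is Archimedean. If
$Z$ has the density property, so does $\pi^{-1}(\Omega)$. If $\pi^{-1}(\Omega)$
has it, then $(\alpha\circ\pi)f$ is negligible for all $f\in K(Z)$ and
$\alpha\in C_c^\infty(\Omega)$. If such sets $\Omega$ cover $\pi(Z)$ and its
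closure, then $Z$ has it.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $f\in K(Z_1\times Z_2)$. Applying density in one variable at a time, we
see that $f$ is killed by $\xi_1\otimes\xi_2$ for all equivariant $\xi_i$. Let
$M_i$ be $\Sc(Z_i)$ modulo negligible functions. Every equivariant distribution
on the product factors through $M_1\otimes M_2$, whose points are separated by
the $\xi_1\otimes\xi_2$. For Archimedean $F$ the tensor product is completed,
and separation holds because the $M_i$ are nuclear Fr\'echet spaces. To pass
from $Z\times\Omega$ to $Z$, tensor with a test function on $\Omega$.

(ii) For $\Phi\in\Sc(G\times Z)$ put $f[g,z]=\int_H\Phi(gh^{-1},hz)dh$ and
$f'(z)=\int_G\Phi(g,z)\chi(g)dg$. Both maps are onto, and
$O_{[1,z]}(f)=O_z(f')$. Frobenius descent is a bijection
$\xi\leftrightarrow\xi'$ of equivariant distributions with $\xi(f)=\xi'(f')$.

(iii) After multiplication by $\alpha\circ\pi$, functions and equivariant
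distributions on $\pi^{-1}(\Omega)$ extend by zero to $Z$, and this
multiplication preserves $K$. Every $f\in\Sc(\pi^{-1}(\Omega))$ is a limit of
functions $(\alpha\circ\pi)f$. In the Archimedean case one sees this by cutting
off along a proper Nash function on $\Omega$. This gives the first two claims,
and the third follows by a partition of unity.
\end{proof}

\section{Linearization and descent}\label{SecRed}

\subsection{Notation}
\begin{itemize}
\item $Y:=Y(V):=\g\times V$, $K:=K_\chi:=K(Y)$ and $q(v):=\la v,v\ra$.
\item $\psi$ is a non-trivial unitary character of $F$.
\item If $E=F\times F$ we also write $Y=\gl_n(F)\times F^n\times(F^n)^*$, with
points $(A,v,\phi)$ and $q=\phi(v)$.
\end{itemize}
In characteristic zero we also use the following.
\begin{itemize}
\item $\iota\in E^\times$ satisfies $\bar\iota=-\iota$ if $E\ne F$, and
$\iota=1$ if $E=F$.
\item $q_j(A,v):=\la(\iota A)^jv,v\ra\in F$. It is zero if $E=F$ and $j$ is odd.
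\item $(A,B):=\tr_E(AB)\in F$, and $\Fou$ is the Fourier transform in the
variable $A\in\g$ with respect to $\psi((A,B))$.
\item $\sigma_tf:=\Fou\big(\psi(-t(A,A)/2)f\big)$ for $t\in F$.
\end{itemize}

\subsection{Proof that Theorem \ref{C} implies Theorems \ref{A} and \ref{B}}

We apply Lemma \ref{Formal} with $\pi$ the characteristic polynomial, together
with $\det^{-1}$ on a group. Block decomposition identifies the Lie algebra of
$G'$ with the product of $Y$ and a trivial representation, compatibly with
regularity. So this Lie algebra has the density property. Theorem \ref{A}
follows by restricting to $\det\ne0$.

Let $E$ be a quadratic field extension and $u\bar u=1$. The Cayley transform
$X\mapsto u(1+X)(1-X)^{-1}$ identifies the set $\det(1-X)\neq0$ in the unitary
Lie algebra with the set $\det(\gamma+u)\ne0$ in $G'$. It is equivariant and
preserves regularity, and these sets cover $G'$. The same works for $S_{n+1}$,
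with $X\in\iota\,\gl_{n+1}(F)$.

Let $E=F$ and $W=V\oplus Fe$. We first show that the $G'$-space $G'\times W$ has
the density property, where $(\gamma,w)$ is regular if $w$ is cyclic. Write a
given characteristic polynomial as $P_1P_2$, where $P_2$ is a power of $x+1$ and
$P_1(-1)\ne0$. Nearby polynomials factor accordingly. Their preimage is a finite
disjoint union of spaces induced from subgroups
$\mathrm O(W_1)\times\mathrm O(W_2)$, where $W=W_1\oplus W_2$ and $\gamma$ has
no eigenvalue $-1$ on $W_1$ and no eigenvalue $1$ on $W_2$. The Cayley
transforms with $u=1$ and $u=-1$ identify the inducing space with an open subset
of $Y(W_1)\times Y(W_2)$ defined by characteristic polynomials. So $G'\times W$
has the density property.

For a small neighborhood $\Omega$ of $q(e)$, the subset $q(w)\in\Omega$ is
$G'\times_G(G'\times\Omega)$. Hence the $G$-space $G'$ has the density property.
\qed

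\subsection{Descent}

We prove Theorem \ref{C} by induction on $n$, the case $n=0$ being trivial. From
now on $n\ge1$ and the theorem is assumed in smaller rank, for all fields and
all characters.

\begin{definition}
An invariant polynomial $p:Y\to F$ is \textbf{null} if $\alpha(p)f$ is
negligible for all $f\in K$ and $\alpha\in C_c^\infty(F^\times)$.
\end{definition}

If $p$ factors through an invariant polynomial map $\pi$, then by a partition of
unity it suffices to show that $(\alpha\circ\pi)f$ is negligible for $\alpha$
supported near any given point where $p\ne0$.

\begin{proposition}\label{q}
The polynomial $q$ is null.
\end{proposition}
\begin{proof}
Let $q(v_0)\neq0$ and let $H$ be the stabilizer of $v_0$. Over a small
neighborhood $\Omega$ of $q(v_0)$, the map $q$ has a section with values in
$E^\times v_0$. By Witt's theorem the subset $q\in\Omega$ of $Y$ is
$G\times_H(\g\times\Omega)$. As an $H$-space, $\g$ is the product of
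$Y(v_0^\perp)$ and a trivial representation, compatibly with regularity. Apply
the induction hypothesis and Lemma \ref{Formal}.
\end{proof}

Since $O_y(f)$ is continuous in the regular point $y$, we get the following.

\begin{corollary}\label{Kchar}
A function $f$ lies in $K$ if and only if $\alpha(q)f$ is negligible for all
$\alpha\in C_c^\infty(F^\times)$. In particular, in characteristic zero the
operators $\sigma_t^{\pm1}$ preserve $K$.
\end{corollary}

\begin{proposition}\label{qj}
In characteristic zero all the $q_j$ are null.
\end{proposition}
\begin{proof}
We may assume that $(\iota A)^j$ is self-adjoint, since otherwise $q_j=0$. Let
$\pi$ consist of $q,q_j,q_{2j}$ and the characteristic polynomial of $\iota A$.
Take a point $b$ of its target with $q_j\ne0$. Let $\theta$ be a small multiple
of an $F$-valued compactly supported cutoff function of the characteristic
polynomial, equal to $1$ near $b$. Then $\det(1+\theta(A)(\iota A)^j)$ is
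uniformly close to $1$. So
\[
\nu(A,v):=\big(A,\;v+\theta(A)(\iota A)^jv\big)
\]
is a $G$-equivariant automorphism of $Y$ that preserves $\Sc(Y)$ and the regular
set. It therefore preserves $K$ and negligibility, and $\alpha(q\circ\nu)f$ is
negligible for $f\in K$ and $\alpha\in C_c^\infty(F^\times)$. But
$q\circ\nu=q+2\theta q_j+\theta^2q_{2j}$ is non-zero at $b$ when the multiple is
small and non-zero.
\end{proof}

\begin{proposition}\label{charpoly}
Let $F$ be Archimedean and $E\ne F$. Then the non-leading coefficients of the
characteristic polynomial of the traceless part of $\iota A$ are null.
\end{proposition}
\begin{proof}
Let $P\in F[x]$ be monic of degree $n$, with at least two distinct complex
roots. Consider the part of $Y$ where the characteristic polynomial of $\iota A$
is close to $P$. If $P$ has a non-trivial coprime factorization over $F$, this
part is a finite disjoint union of spaces induced from open subsets of
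$Y(V_1)\times Y(V_2)$, where $V=V_1\oplus V_2$.

Otherwise $F=\R$ and $P=P_1\bar P_1$ with coprime factors. Then $\R[\iota A]$
contains a self-adjoint complex structure, and our set is induced from an open
subset of the space $Y$ of the group $\GL_{n/2}(\C)$. In both cases the open
subsets are defined by characteristic polynomials and regular points correspond.
Apply the induction hypothesis and Lemma \ref{Formal}.
\end{proof}

\section{The general linear group over non-Archimedean fields}\label{SecGL}

In this section $F$ is non-Archimedean of any characteristic, $G=\GL_n(F)$ and
$\chi=\eta\circ\det$.

\subsection{Reduction to the key proposition}

Transposition replaces $\eta$ by $\eta^{-1}$, so we may assume that
$|\eta|=|\cdot|^s$ with $s\ge0$. Put $\mu:=\eta|\cdot|$. Then
\begin{equation}\label{mu}
\mu^m\ne1\quad\text{for all }m\geq1 .
\end{equation}
The Fourier transform in $\phi$ identifies the $\chi$-coinvariants of $\Sc(Y)$
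with the $\mu\circ\det$-coinvariants $M$ of $\Sc(\gl_n(F)\times\Hom(F^2,F^n))$.
The group $\SL_2(F)$ acts smoothly on $M$ through $F^2$. Multiplication by
$\psi(cq)$ becomes the unipotent substitution $(v,w)\mapsto(v,w+cv)$.

By Proposition \ref{q}, the image in $M$ of any $f\in K$ is fixed by this
unipotent subgroup. It is also fixed by an open subgroup, and the two generate
$\SL_2(F)$. So it is enough to prove the following.

\begin{proposition}[Key proposition]\label{KeyGL}
$M$ has no non-zero $\SL_2(F)$-fixed vectors.
\end{proposition}

\subsection{Proof of Proposition \ref{KeyGL}}

Let $d=(d_1,\dots,d_r)$ be positive integers and $m\ge0$, with $\sum d_i+m=n$.
Let $Z(d,m)$ be the space of diagrams of $F[x]$-modules
\[
W_0=F[x]^2\xrightarrow{C_1}W_1\xrightarrow{C_2}\cdots
\xrightarrow{C_r}W_r\xrightarrow{C}W .
\]
Here $W_i$ is $F^{d_i}$ with $x$ acting by a matrix $A_i$, and $W$ is $F^m$ with
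$x$ acting by a matrix $A$. The $C_i$ are surjective and $C$ is arbitrary. Thus
$Z(\emptyset,n)=\gl_n(F)\times\Hom(F^2,F^n)$.

The group $G_{d,m}:=\prod\GL_{d_i}(F)\times\GL_m(F)$ acts on $Z(d,m)$ and
commutes with the action of $\SL_2(F)$ on $W_0$. Let $H_i$ be the left derived
functors of the $\mu\circ\det$-coinvariants of smooth $G_{d,m}$-modules. Call a
smooth representation of $G_{d,m}\times\SL_2(F)$ \emph{good} if $H_1=0$ and
$H_0$ has no non-zero $\SL_2(F)$-fixed vectors. By the long exact sequence, an
extension of good representations is good. The proposition follows from the next
two lemmas by induction on $m$.

\begin{lemma}
Let $m>0$. If $\Sc(Z((d,k),m-k))$ is good for $1\le k\le m$, then
$\Sc(Z(d,m))$ is good.
\end{lemma}
\begin{proof}
Stratify $Z(d,m)$ by $k=\dim_F\operatorname{Im}C$. The center of $\GL_m(F)$ acts
trivially on the stratum $k=0$. By \eqref{mu} all $H_i$ vanish for this stratum.

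For $k>0$ the stratum is induced from the parabolic subgroup $P$ stabilizing
$W_{r+1}:=F^k\subset W$. The inducing space is given by
$\operatorname{Im}C=W_{r+1}$, and on it
\[
A=\begin{pmatrix}A_{r+1}&N\\0&A'\end{pmatrix}.
\]
An element $\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$ of the
unipotent radical adds $XA'-A_{r+1}X$ to $N$ and fixes the other data. Take the
Fourier transform in $N$, with dual variable $C':W_{r+1}\to F^{m-k}$. Now this
element acts by multiplication by $\psi(\pm\tr X(A'C'-C'A_{r+1}))$. So the
coinvariants of the unipotent radical are the test functions on the closed set
$A'C'=C'A_{r+1}$. This set is $Z((d,k),m-k)$.

Shapiro's lemma introduces a twist by $\delta_P^{-1}$, where $\delta_P$ is the
modulus of the action on $N$. The Jacobian of the Fourier transform cancels it.
Since unipotent coinvariants are exact, the stratum has the same $H_i$ as
$Z((d,k),m-k)$, compatibly with the action of $\SL_2(F)$.
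\end{proof}

\begin{lemma}
$\Sc(Z(d,0))$ is good.
\end{lemma}
\begin{proof}
The quotient of $Z(d,0)$ by $G_{d,0}$ is the space of chains of kernels
$I_1\subset\dots\subset I_r\subset F[x]^2$. It embeds in a product of
Grassmannians. The quotient map is a principal bundle, trivial on each open set
where prescribed monomials give bases of the $W_i$. Hence $H_1=0$, and
integration over $G_{d,0}$ embeds $H_0$ in the space of locally constant
functions $\Phi$ with $\Phi(gz)=\mu(\det g)^{-1}\Phi(z)$. Suppose that such a
$\Phi$ is $\SL_2(F)$-invariant and $\Phi(z)\ne0$.

By the Hermite normal form, $I_i=M_r\cdots M_iF[x]^2$, where the $M_i$ are upper
triangular with monic diagonal entries. Varying the lower coefficients of these
entries moves $z$ continuously, because the same monomials remain bases of the
quotients. So we may assume that the characteristic polynomial of $A_1$ is
squarefree. Then $W_1$ has finitely many maximal submodules, and none contains
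$C_1(F^2)$. As $F$ is infinite, $W_1$ is generated by the image of one vector of
$F^2$. By invariance we may take it to be the first basis vector.

Let $(v,w)$ be the images in $W_1$ of the basis of $F^2$. Replacing them by
$(v,t^2w)$ gives a point $z_t\in Z(d,0)$ for every $t\in F$, including $t=0$.
For $t\ne0$ this point is obtained from $z$ by a diagonal element of $\SL_2(F)$
and the scalar $t\in G_{d,0}$. Thus $\Phi(z_t)=\mu(t)^{-n}\Phi(z)$. Since $\Phi$
is constant near $z_0$, we get $\mu^n=1$, contradicting \eqref{mu}.
\end{proof}

\section{Unitary and orthogonal groups over non-Archimedean fields}\label{SecUO}

In this section $F$ is $p$-adic and $E$ is a field. We write $\Sc=\Sc(Y)$,
denote $\chi$-coinvariants by the subscript $G$, and let $\bar K$ be the image
of $K$ in $\Sc_G$. Isotropic means totally isotropic. For $t,c\in F$ put
\[
R_{j,t,c}:=\sigma_t^{-1}\circ\psi(cq_j)\circ\sigma_t .
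\]
These operators commute with $G$. By Corollary \ref{Kchar} and Proposition
\ref{qj} they fix $\bar K$ pointwise. Let $\Gamma_r$ be the group generated by
those with $j\in\{2r,2r+1\}$.

\subsection{Flags}

A \emph{flag of length $r\ge0$} is a chain $U$ of isotropic subspaces
$U_1\subset\dots\subset U_r$, with repetitions allowed. Choose a grading
$V=\bigoplus_{|i|\le r}V_i$ with $V_i$ dual to $V_{-i}$ and
$U_k=V_r\oplus\dots\oplus V_{r-k+1}$. It induces a grading of $\g$. Let $P$ be
the stabilizer of $U$, and put $\p=\g_{\ge0}$ and $\n=\g_{>0}$. The \emph{type}
of $U$ is $d=(\dim V_r,\dots,\dim V_1)$. We order types of the same length
lexicographically.

For $z=(v,a,b)\in Z_U:=V_r\times\g_{-1}\times\g_{-1}$ and $A_0\in\g_0$ put
\[
f_U(z,A_0):=\int_\n f(a+A_0+N,v)\,\psi((b,N))\,dN .
\]
For $r=0$ this is $f$ itself. The condition $f_U=0$ says that the restriction of
$f$ to $\g_{\ge-1}\times V_r$ has zero integrals along
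$\g_{\ge2}=\g_{\ge-1}^\perp$. It does not depend on the grading. Define
\begin{align*}
\Sc_r&:=\{f\mid f_U=0\text{ for all $U$ of length }r\},\\
\Sc_{<d}&:=\{f\mid f_U=0\text{ for all $U$ of type smaller than }d\}.
\end{align*}
Call $z$ \emph{cyclic} if $V_r=Ev$ and $V_{i-1}=aV_i+bV_i$ for $2\le i\le r$.
Put $X(z):=aV_1+bV_1\subset V_0$. For $r=0$ every $z$ is cyclic by definition,
and $X(z):=Ev$. The cyclic points form an open set $Z_U^\circ$.

Flags $U'$ of length $r+1$ extending $U$ correspond to isotropic subspaces
$X\subset V_0$. A splitting $V_0=X\oplus V_0'\oplus X^*$ grades $\m:=\g_0$, with
$\m_{\ge-1}=\{A_0\mid\la A_0X,X\ra=0\}$. Define a surjection
$\rho_X:\Sc(\g_0)\to\Sc(\m_{-1}\times\m_{-1}\times\m_0)$ by
\[
\rho_X\Phi(a',b',A'):=\int_{\m_{>0}}\Phi(a'+A'+N)\,\psi((b',N))\,dN .
\]
The points of $Z_{U'}$ are the $z'=(v,a+a',b+b')$ with $z=(v,a,b)\in Z_U$ and
$X(z)\subset X$. We have
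\begin{equation}\label{refine}
f_{U'}(z',A')=\rho_X\big(f_U(z,\cdot)\big)(a',b',A').
\end{equation}
In particular $\Sc_r\subset\Sc_{r+1}$. The point $z'$ is cyclic if and only if
$z$ is cyclic and $X=X(z)$.

For $U$ of type $d$ put $I_d:=\Ind_P^G\Sc(Z_U^\circ\times\g_0)$, with the action
of $P$ for which $f\mapsto f_U$ is equivariant.

\begin{lemma}\label{Filt}
The map $f\mapsto(g\mapsto(gf)_U)$ takes $\Sc_{<d}$ onto $I_d$. Moreover, for a
type $(d,k)$, already $\Sc_{<d}\cap\Sc_{<(d,k)}$ maps onto $I_{(d,k)}$.
\end{lemma}
\begin{proof}
Step 1. The image lies in $I_d$.

Let $z$ be non-cyclic. Then we can shrink $U_1$ to $Ev$, or shrink some $U_k$ to
$U_{k-1}+aU_{k-1}+bU_{k-1}$, and get a flag $\tilde U$ of smaller type. Its
space $\tilde\g_{\ge-1}$ is defined by $A\tilde U_l\subset\tilde U_{l+1}$ for
$l\le r$, where $\tilde U_{r+1}:=\tilde U_r^\perp$. It contains $a$, $b$ and
$\p$. So the functional $f\mapsto f_U(z,A_0)$ is supported on
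$\tilde\g_{\ge-1}\times\tilde U_1$ and invariant under translation by
$\tilde\g_{\ge-1}^\perp$. Hence it factors through $f_{\tilde U}$ and kills
$\Sc_{<d}$.

Step 2. Surjectivity.

We use induction on the length, the case $r=0$ being trivial. View $I_d$ as the
compactly supported sections of an $l$-sheaf on $\cZ=G\times_PZ_U^\circ$ with
stalks $\Sc(\g_0)$. Let $\cZ_k$ be the subset where $X(z)$ is isotropic of
dimension $k$. The unions $\cZ_{\le k}$ are closed.

By the description of the cyclic points $z'$, the space $I_{(d,k)}$ consists of
the compactly supported sections of a sheaf on $\cZ_k$. The maps $\rho_{X(z)}$
define a morphism to it from the restriction of the first sheaf. Indeed, locally
on $\cZ_k$ the flag and $X(z)$ are made constant by elements of $G$ close to
$1$. This morphism is onto on stalks. So any element of $I_{(d,k)}$ comes from
some $\Phi\in I_d$ that vanishes on $\cZ_{\le k-1}$. Lift $\Phi$ to
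$f\in\Sc_{<d}$. By \eqref{refine}, $f\in\Sc_{<(d,k)}$.
\end{proof}

\subsection{The key lemma}

To a linear form $\ell(A_0,B_0)=(y,A_0)-(x,B_0)$ on $\g_0\times\g_0$ attach the
operator
\[
W_\ell\Phi(A_0):=\psi\big((y,A_0+x/2)\big)\,\Phi(A_0+x)
\]
on $\Sc(\g_0)$. These operators define a smooth action of a Heisenberg group:
$W_\ell W_{\ell'}=\psi(\{\ell,\ell'\}/2)W_{\ell+\ell'}$ for a symplectic form
$\{\,,\}$.

\begin{lemma}\label{Formulas}
Fix $z=(v,a,b)$ and write $A=a+A_0$, $B=b+B_0$. The following operators on $\Sc$
act on $f_U(z,\cdot)$ as indicated.
\begin{enumerate}
\item[(i)] For $N\in\g_{\ge2}$, $\exp(-N)$ acts by the scalar
$\psi(-(N,[a,b]))$.
\item[(ii)] For $N\in\g_1$, $\exp(-N)$ acts by $W_\ell$ with
$\ell=-(N,[A_0,b]+[a,B_0])$.
\item[(iii)] $R_{j,t,c}$ acts trivially if $j<2r$, by the scalar
$\psi(cq_{2r}(b+ta,v))$ if $j=2r$, and by $W_\ell$ with
$\ell=cq_{2r+1}(B+tA,v)$ if $j=2r+1$.
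\end{enumerate}
\end{lemma}
\begin{proof}
For $N\in\g_1$, the components of $\Ad(\exp N)(a+A_0+A_1+\cdots)$ in degrees
$-1,0,1$ are
\[
a,\qquad A_0+[N,a],\qquad A_1+[N,A_0+\tfrac12[N,a]].
\]
For $N\in\g_2$ they are $a$, $A_0$, $A_1+[N,a]$. A change of variables gives (i)
and (ii).

Let $\sigma_t^0$ be the analog of $\sigma_t$ on $\g_0$. On $\g_{\ge-1}$ half the
quadratic form equals $(A_0,A_0)/2+(a,A_1)$. Together with Fourier inversion,
this gives, up to a constant factor,
\[
(\sigma_tf)_U(v,b+ta,-a,\cdot)=\sigma_t^0\big(f_U(v,a,b,\cdot)\big).
\]
Since $v\in V_r$ pairs only with $V_{-r}$, the function
$q_j(a+A_0+A_1+\cdots,v)$ vanishes for $j<2r$. It equals $q_{2r}(a,v)$ for
$j=2r$. For $j=2r+1$ it equals $q_{2r+1}(a+A_0,v)$, which is linear in $A_0$.
Finally, $(\sigma_t^0)^{-1}\psi((y,\cdot))\sigma_t^0=W_\ell$ with
$\ell=(y,B_0+tA_0)$. This proves (iii).
\end{proof}

\begin{lemma}[Key Lemma]\label{Key}
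Let $z$ be cyclic, and let $\lambda\ne0$ be a distribution on $\g_0$ fixed by
the operators of Lemma \ref{Formulas}. Then $X(z)$ is isotropic and $\lambda$
factors through $\rho_{X(z)}$.
\end{lemma}
\begin{proof}
The scalars must be trivial, so $[a,b]=0$ and $q_{2r}(b+ta,v)=0$ for all $t$.
The set of forms $\ell$ in (ii) and (iii) is stable under scaling. Hence these
forms are pairwise orthogonal for $\{\,,\}$, and $W_\ell$ fixes $\lambda$ for
every $\ell$ in their span.

Let $(A_0,B_0)$ be a common zero of these forms. Then $[A,B]\in\g_0$. Consider
$\la w(A,B)v,v\ra$ for a word $w$ of length at most $2r+1$. Exchanging two
adjacent letters does not change it, since the remaining letters lower the
degree by at most $2r-1$. We also have $\la(B+tA)^jv,v\ra=0$ for all $t$ and all
$j\le2r+1$. Expanding in $t$, we conclude that $\la w(A,B)v,v\ra=0$ for all such
words.

As $z$ is cyclic, the vectors $w(A,B)v$ with $w$ of length at most $r$ span
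$U_r\oplus X(z)$. So this space is isotropic and orthogonal to its images under
$A$ and $B$. Thus $X(z)$ is isotropic, and $A_0,B_0\in\m_{\ge-1}$ for $X=X(z)$.

It follows that the span of our forms contains $(y,A_0)$ and $(y,B_0)$ for all
$y\in\m_{\ge2}$. So $\lambda$ is supported on $\m_{\ge-1}$ and invariant under
translation by $\m_{\ge2}$. This is the claim.
\end{proof}

\subsection{End of the proof}

\begin{proposition}\label{Inj}
The map $\bar K\to(\Sc/\Sc_r)_G$ is injective for every $r$.
\end{proposition}
\begin{proof}
We have $\Sc_0=0$. Assume the claim for $r$.

Step 1. $\bar K$ injects into $(\Sc/\Sc_r)_{G\times\Gamma_r}$.

By Lemma \ref{Formulas}, $\Gamma_r$ preserves $\Sc_r$ and $\Sc_{r+1}$. It acts
on $f_U(z,\cdot)$ by elements of the Heisenberg group that depend continuously
on $z$. This group is a union of compact open subgroups, and $f_U$ is locally
constant with compact support. So $f_U$ has a finite orbit under any finitely
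generated subgroup of $\Gamma_r$. The spaces $G/P$ are compact, so the same
holds for the class of $f$ in $\Sc/\Sc_r$. By averaging, the $\Gamma_r$-fixed
vectors of $(\Sc/\Sc_r)_G$ inject into its $\Gamma_r$-coinvariants.

Step 2. $(\Sc_{r+1}/\Sc_r)_{G\times\Gamma_r}=0$.

Filter $\Sc_{r+1}/\Sc_r$ by the spaces $\Sc_{r+1}\cap\Sc_{<d}$, with $d$ of
length $r$. Let $J\subset\Sc(Z_U^\circ\times\g_0)$ consist of the $\Phi$ with
$\rho_X\Phi(z,\cdot)=0$ for all $z$ and all isotropic $X\supset X(z)$. By
\eqref{refine} the graded piece of type $d$ embeds in $\Ind_P^GJ$.

This embedding is onto. Indeed, lift an element of $\Ind_P^GJ$ to
$f\in\Sc_{<d}$. The smallest type $(d',k)$ for which some $f_{U'}$ is non-zero
has $d'>d$. By Lemma \ref{Filt} we can remove it by subtracting an element of
$\Sc_{<d'}\cap\Sc_{<(d',k)}$. This does not change the image in $I_d$. After
finitely many steps, $f\in\Sc_{r+1}$.

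Since $\chi$ is trivial on $\exp\n$, it remains to show that $J$ has zero
coinvariants under $\exp\n\times\Gamma_r$. Now $J$ is an $l$-sheaf on
$Z_U^\circ$ and the group acts on each stalk $J_z\subset\Sc(\g_0)$, so we can
check this on stalks. By Lemma \ref{Key}, $J_z$ maps to zero in the coinvariants
of $\Sc(\g_0)$. Coinvariants are exact here, again because finitely generated
subgroups have finite orbits. So those of $J_z$ vanish.

By Step 2 the injection of Step 1 factors through $(\Sc/\Sc_{r+1})_G$.
\end{proof}

Fix $t\in F^\times$ with $|t|\ne1$ and put $s_tf(A,v):=f(A,tv)$. The metaplectic
cover of $\SL_2(F)$ acts smoothly on $\Sc_G$ by the Weil representation of
$(V,q)$. As in section \ref{SecGL}, the stabilizer of any element of $\bar K$
maps onto $\SL_2(F)$. A lift of $\operatorname{diag}(t,t^{-1})$ acts by
$|t|^{\dim_FV/2}s_t$ times a constant of modulus one. So a non-zero element of
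$\bar K$ is an eigenvector of $s_t$ with eigenvalue of modulus different from
$1$.

Now take $r=n+1$. By Lemma \ref{Filt}, $\Sc/\Sc_r$ has a finite filtration with
quotients $I_d$. In every type some $V_i$ with $i\ge1$ is zero, so $I_d\neq0$
forces $V_1=0$. Let $g_t\in G$ act by $t$, $1$, $t^{-1}$ on $V_{>0}$, $V_0$,
$V_{<0}$. Since $V_1=0$, it centralizes $\g_{-1}\oplus\g_0\oplus\g_1$. Therefore
\[
(g_t^{-1}f)_U=\delta_P(g_t)^{-1}(s_tf)_U,\qquad
\delta_P:=|\det\Ad|_\n| .
\]
By Frobenius descent $s_t$ acts on $(I_d)_G$ by $\chi(g_t)^{-1}$. This is
$\pm1$, because $g_t$ is conjugate to its inverse. So all eigenvalues of $s_t$
on $(\Sc/\Sc_r)_G$ are $\pm1$, and Proposition \ref{Inj} gives $\bar K=0$. \qed

\section{The Archimedean case}\label{SecArch}

Let $L_\chi$ be the space of $\chi$-equivariant distributions modulo those that
vanish on $K_\chi$. We have to show that $L:=\bigoplus_\chi L_\chi$ is zero. We
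use the following notation.
\begin{itemize}
\item $\g^\circ\subset\g$ is the traceless part. $D$ is the complex Weyl algebra
of $\g^\circ\times V$, acting on functions and distributions on $Y$. For $F=\C$
we take only holomorphic operators.
\item $H:=\SL_n(\C)$ if $E\ne F$, and $H:=\mathrm O_n(\C)$ if $E=F$. Its Lie
algebra $\h$ maps to $D$ and kills equivariant distributions. The algebra $D^H$
is spanned by operators that transform under $G$ by characters.
\item $h:=\sum v_i\partial_{v_i}+\frac12\dim_FV$, and $q^\vee$ is the Laplacian
of $q$. Then $q,h,q^\vee$ span a copy of $\sll_2$ in $D^H$, which comes from the
Weil representation $\omega$ of $(V,q)$.
\item If $E\ne F$, the complex form of $V$ is $\C^n\times(\C^n)^*$. We put
$\Delta_+:=\det(v,Av,\dots,A^{n-1}v)$ and
$\Delta_-:=\det(\phi,\phi A,\dots,\phi A^{n-1})$. They lie in $D^H$.
\end{itemize}

\subsection{Reduction to a statement on $D$-modules}

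Let $\|f\|_N:=\sum_{|i|+|j|\le N}\|y^i\partial^jf\|_{L^2}$. Fix a smooth
function $\alpha$ on $\C$ that is $0$ near $0$ and $1$ outside the unit disc,
and depends only on the absolute value. Put
$\alpha_\delta(x):=\alpha(x/\delta)-\alpha(\delta x)$. By the Leibniz rule, for
any polynomial $p$ and any $k>N$,
\begin{equation}\label{cut}
\|\alpha_\delta(p)p^kf-p^kf\|_N\to0\quad\text{as }\delta\to0 .
\end{equation}
Hence, if $p$ is null and an equivariant $\xi$ is continuous for $\|\cdot\|_N$,
then $\xi(p^kK)=0$ for all $k>N$.

\begin{lemma}\label{Fin}
The algebra $D^H$ acts on $L$, and the action of $\sll_2$ is locally finite.
\end{lemma}
\begin{proof}
By the above, $f\in K_\chi$ if and only if each $\chi$-equivariant $\xi$ kills
$q^kf$ for large $k$. For the ``if'' part take $\xi=O_y$ with $q(y)\neq0$. Let
$T\in D^H$ transform by a character. The identity
\[
q^kT=\sum_{i\le\operatorname{ord}T}\binom ki(\operatorname{ad}q)^i(T)\,q^{k-i}
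\]
shows that $T$ maps $K_\chi$ to $K_{\chi'}$ for the corresponding twist $\chi'$.
So $D^H$ acts on $L$.

Let $\xi$ be equivariant and continuous for $\|\cdot\|_N$, and let $k>N$. All
the $\xi\circ\omega(g)$ are equivariant and continuous for the same norm. So
$q^k$ annihilates the $\sll_2$-module of functions $g\mapsto\xi(\omega(g)f)$,
$f\in K$. The annihilator is a two-sided ideal, so it contains $(q^\vee)^k$ too.
Thus $q^k$ and $(q^\vee)^k$ both kill the class of $\xi$. Such a vector
generates a finite-dimensional $\sll_2$-module \cite[\S1.7.3]{Gou}.
\end{proof}

\begin{lemma}\label{Delta}
If $E\ne F$, then $\Delta_+$ and $\Delta_-$ act locally nilpotently on $L$.
\end{lemma}
\begin{proof}
By symmetry we treat $\Delta_+$. Let $\xi$ be $\chi$-equivariant, let $k$ be
large, and let $f\in K_{\chi'}$ with $\chi'=\chi\det^k$. By \eqref{cut},
$\xi(\Delta_+^kf)$ is the limit of $\xi(f_\delta)$, where
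$f_\delta:=\alpha_\delta(\Delta_+)\Delta_+^kf$.

In the unitary case $|\Delta_+|$ is invariant and $\{\Delta_+\neq0\}$ is the
regular set. Locally over the space of invariants this set is $G\times\Omega$.
As $f_\delta\in K_\chi$, Lemma \ref{Formal} gives $\xi(f_\delta)=0$.

For $G=\GL_n(F)$, the map $(g,a)\mapsto g\,s(a)$ is an isomorphism
$G\times F^{2n}\to\{\Delta_+\ne0\}$. Here $s(a)$ consists of a companion matrix,
the first basis vector and an arbitrary covector. Both $g$ and $a$ are
polynomial functions on $Y$, and $\det g=\Delta_+$. By Frobenius descent there
is $\xi_0\in\Sc^*(F^{2n})$, depending only on $\xi$, such that
$\xi(f_\delta)=\xi_0(J_\delta)$, where
\[
J_\delta(a)=\int_G\alpha_\delta(\det g)f(g\,s(a))\chi'(g)\,dg .
\]
Each $a$-derivative of $f(g\,s(a))$ is $O(|\det g|^{-l}(1+\|g\|+\|a\|)^{-M})$
for all $M$, where $l$ depends only on the order of the derivative. So for large
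$k$ the $J_\delta$ converge, in a seminorm that bounds $\xi_0$, to the
continuous function $\int_Gf(g\,s(a))\chi'(g)dg$. This function vanishes on the
dense set where $s(a)$ is regular, so it is zero.
\end{proof}

Suppose that $L\neq0$. By Lemma \ref{Fin} there is a non-zero $\bar\xi\in L$
with $h\bar\xi=m_0\bar\xi$ and $m_0\in\Z_{\ge0}$. Let $I$ be its annihilator in
$D^H$ and put
\[
\cN:=D/(DI+D\h).
\]
Then $\cN\ne0$. Otherwise, averaging over $H$ would give $1\in I+(D\h)^H$, and
both summands kill $\bar\xi$.

Let $Z$ be the singular support of $\cN$ for the Bernstein filtration. It is
non-empty, and it is coisotropic by Gabber's theorem \cite{Gab}. It is
$\SL_2(\C)$-invariant, since $\cN$ is generated by a finite-dimensional
$\sll_2$-module. Write its points as $(A,B,v,v^*)$, where $A,B$ lie in the
complex form of $\g^\circ$ and $B,v^*$ are the cotangent variables.

The moment map vanishes on $Z$. Null polynomials and their conjugates by the
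$\sigma_t$ act locally nilpotently on $L$. So Propositions \ref{qj} and
\ref{charpoly} and Lemma \ref{Delta} give further equations for $Z$. We show
that they lead to a contradiction.

\subsection{General linear and unitary groups}\label{SecCount}

Write the points of $Z$ as $(A,B,x,y)$, with $A,B\in\sll_n(\C)$, $x:\C^2\to\C^n$
and $y:\C^n\to\C^2$. Here $v$ is the first column of $x$, $\phi$ is the second
row of $y$, and $\SL_2(\C)$ acts through $\C^2$. With suitable scaling of the
cotangent variables, on $Z$ we have
\[
[A,B]+xy=0,\quad A,B\text{ nilpotent},\quad \phi(A^jv)=0,\quad
\Delta_+=\Delta_-=0 .
\]
By $\SL_2(\C)$-invariance the matrix $yA^jx$ is scalar. Its trace is
$-\tr(A^j[A,B])=0$. Hence $yA^jx=0$ for all $j$.

Let $Z_0$ be an irreducible component of $Z$. It is coisotropic, so
$\dim Z_0\ge n^2-1+2n$. Let $\mathcal O$ be the nilpotent orbit of $A$ at a
generic point of $Z_0$. The Hamiltonian flows of the functions of $A$ vanishing
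on $\mathcal O$ preserve $Z_0$. They add to $B$ arbitrary elements of the
centralizer of $A$ in $\sll_n$. So this centralizer consists of nilpotent
matrices, and $A$ has one Jordan block. Thus $\dim\mathcal O=n^2-n$, and $B$ is
determined by $(A,x,y)$ up to a space of dimension $n-1$.

It remains to show that, for the upper triangular Jordan block $A$, the possible
pairs $(x,y)$ have dimension less than $2n$. Since $yA^jx=0$, we have
$\operatorname{Im}x\subset\ker A^k\subset\ker y$ for some $0\le k\le n$. For
each $k$ this is a linear space of dimension $2n$, so we need one more equation.

For $k=n$ it is $\Delta_+=0$, and for $k=0$ it is $\Delta_-=0$. For $0<k<n$ we
argue as in \cite{Gou}. The matrix $[A,B]=-xy$ is strictly upper triangular, so
$B$ is upper triangular. Being nilpotent, $B$ is strictly upper triangular.
Hence $(xy)_{k,k+1}=0$, which is a non-trivial equation. \qed

\subsection{Orthogonal groups}\label{SecOrth}

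The group $\mathrm{SO}_n(\C)$ acts algebraically on $\cN$, and $h$ acts
semisimply with integer eigenvalues. Call $(\lambda,m)$ a \emph{type} if the
representation of highest weight $\lambda\in\Z^{\lfloor n/2\rfloor}$ occurs in
the $m$-eigenspace of $h$. For example, $(0,m_0)$ is a type. Put
$\|\lambda\|:=\sum|\lambda_i|$.

\begin{lemma}
The function $m-\|\lambda\|$ is bounded above on the set of types.
\end{lemma}
\begin{proof}
On $Z$, the commutator $[A,B]$ is proportional to $v\wedge v^*$, and
$\la(B+tA)^jv,v\ra=0$ for all $t$ and $j$. Exchanging adjacent letters in
$\la w(A,B)v,v\ra$ changes it by multiples of such expressions for shorter
words. By induction on the length, all of them vanish. So $v$ lies in an
isotropic subspace $U$ stable under $A$ and $B$.

Let $\gamma(t)$ act by $t$ on $U$, by $t^{-1}$ on a dual isotropic subspace, and
trivially on their orthogonal complement. Let $\kappa(t)$ send $(v,v^*)$ to
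$(t^{-1}v,tv^*)$. Then our point has a limit under $\gamma(t)\kappa(t)$ as
$t\to0$.

Suppose that $(\lambda,m)$ occurs in the reduced ring $\C[Z]$, graded by
$\operatorname{ad}h$. Take a point where this subrepresentation does not vanish.
The existence of the limit shows that $\gamma$ has a weight of absolute value at
least $m$ on it. So $m\le\|\lambda\|$. Finally, $\operatorname{gr}\cN$ has a
finite filtration by quotients of modules $\C[Z]\otimes\Pi$ with
$\dim\Pi<\infty$. This changes the bound by a constant.
\end{proof}

Let $c\ge m_0\ge0$ be the maximum, and call the types that attain it
\emph{extremal}. The next proposition gives the required contradiction.

\begin{proposition}
$c\le-n/2$.
\end{proposition}
\begin{proof}
Step 1. Choice of a grading.

Say that a sequence of extremal types has \emph{pattern}
$\eps\in\{0,\pm1\}^{\lfloor n/2\rfloor}$ if $\eps_i\lambda_i\to+\infty$ when
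$\eps_i\ne0$, and $\lambda_i$ is constant when $\eps_i=0$. Constant sequences
have pattern $0$. Fix a pattern that occurs and has the largest number of
non-zero entries. View $\eps$ as a dominant element of the Cartan subalgebra of
$\h$, and put $\beta:=h-\eps\in D$.

Along a sequence of pattern $\eps$, the number
$\beta(\lambda,m)=m-\sum\eps_i\lambda_i$ is eventually the constant
$c+\sum_{\eps_i=0}|\lambda_i|$. These constants are bounded, since otherwise a
diagonal argument gives a pattern with more non-zero entries. Fix a sequence for
which the constant is largest.

Let $\Lambda\subset D$ be the span of the linear elements of positive
$\beta$-weight. They commute with each other. Let $\mathfrak l\subset\h$ be the
centralizer of $\eps$, let $\uu\subset\h$ be the part of positive
$\beta$-weight, and let $u$ be the trace of $\beta$ on $\uu$. For a term
$(\lambda,m)$ of our sequence, let $\tau$ be the irreducible
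$\mathfrak l\oplus\C h$-module with this highest weight. It occurs in
$H_0(\uu,\cN)$.

Step 2. For a term far enough along, no constituent of
$\tau\otimes\bigwedge^p\Lambda$ with $p\ge1$ occurs in $H_*(\uu,\cN)$.

The weights of linear elements are $(\zeta,0)$ with $\zeta$ a root or zero, and
$(\zeta,\pm1)$ with $\zeta$ a weight of $V$. If such a weight has $\beta>0$,
then $\sum_{\eps_i=0}|\zeta_i|\le1\le\beta$. A constituent has highest weight
$(\lambda',m')$ equal to $(\lambda,m)$ plus a sum of $p$ such weights. Far along
the sequence it follows that
\[
m'-\|\lambda'\|\ge c,\qquad\beta(\lambda',m')>\beta(\lambda,m).
\]
If some $(\lambda',m')$ were a type for infinitely many terms, we would get a
sequence of pattern $\eps$ with a larger constant. So far along none is a type.

Also, $\lambda'$ is then dominant for $\h$, since it is dominant for
$\mathfrak l$ and large on the roots positive on $\eps$. By Kostant's theorem
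\cite{Kos}, the highest weights in $H_*(\uu,\cN)$ have the form
$(w(\lambda''+\rho)-\rho,m'')$, where $(\lambda'',m'')$ is a type and $w$ is in
the Weyl group. Such a weight is dominant only for $w=1$. This proves Step 2.

Step 3. The Koszul complex.

Let $C^p:=\Hom(\bigwedge^p\Lambda,\cN)$. It is a complex of
$\mathfrak l\oplus\uu\oplus\C h$-modules. Filter $\bigwedge^p\Lambda$ so that
$\uu$ acts trivially on the quotients. Step 2 then shows that $\tau$ does not
occur in $H_*(\uu,C^p)$ for $p\ge1$. It does occur in $H_0(\uu,C^0)$. By the two
hyperhomology spectral sequences, it occurs in some $H_j(\uu,H^p(C))$.

Let $x_i$ be a basis of $\Lambda$ with $\beta$-weights $\beta_i$. Let $y_i$ be
linear elements of weights $-\beta_i$ with $[y_i,x_j]=\delta_{ij}$. As $\beta$
is a symmetrically ordered quadratic element,
\[
\beta=\sum\beta_iy_ix_i-\tfrac12\sum\beta_i,\qquad\sum\beta_i=2u+n .
\]
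In the second sum, the coordinates and the derivatives on $\g$ each contribute
$u$, and the coordinates on $V$ contribute $n$.

Let $\theta_i$ be the dual basis of $\Lambda^*$. The anticommutator of the
differential $\sum x_i\theta_i$ with $\sum\beta_iy_i\,\partial/\partial\theta_i$
is
\[
\sum\beta_i\big(y_ix_i-\theta_i\,\partial/\partial\theta_i\big).
\]
This is the action of $\beta+u+n/2$ on $C$. So $\beta$ acts on $H^p(C)$ by
$-u-n/2$, and its weights on $H_j(\uu,H^p(C))$ are at most $-n/2$. Therefore
$c\le\beta(\lambda,m)\le-n/2$.
\end{proof}

This completes the proof of Theorem \ref{C}.

\end{document}
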